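\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\oT}{\overline{\mathcal T}}
\newcommand{\Nz}{\mathbb N}
\newcommand{\Zz}{\mathbb Z}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\lf}{lf}

\begin{document}

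\title[Ideal lattices of reduced group C*-algebras]{Ideal lattices of reduced group C*-algebras and groups acting on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a discrete group $G$, we consider its permutation representations on the powers of the Furstenberg boundary. We show that their kernels form a strictly decreasing sequence of ideals of $C^*_r(G)$, unless the quotient of $G$ by its amenable radical is C*-simple. In particular, a reduced group C*-algebra with a unique tracial state is either simple or has infinitely many ideals.

We then determine the whole ideal lattice for a countable group which has trivial amenable radical and is not C*-simple. Its ideals correspond to the invariant hereditary families of finite subtrees of a tree. Every ideal is generated by elements of the integral group ring, and every primitive ideal is induced from an amenable subgroup.
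\end{abstract}

\maketitle

\section{Introduction}

The reduced C*-algebra $C^*_r(G)$ of a discrete group $G$ has a unique tracial state exactly when the amenable radical $R(G)$ is trivial. It is simple, in which case $G$ is called \emph{C*-simple}, exactly when $G$ acts freely on its Furstenberg boundary $\partial_FG$ (\cite{KK17}, \cite{BKKO17}). Le Boudec \cite{LB17} found groups which have the first property but not the second. This paper is about the ideals of $C^*_r(G)$ for such groups.

Brix, Bruce, Li and Scarparo proved in \cite[Theorem 3.1]{BBLS} that the maximal ideals of $C^*_r(G)$ are induced from the stabilizers $G_x$, $x\in\partial_FG$. They also showed that this Effros--Hahn type statement can fail for primitive ideals \cite[Example 3.8]{BBLS}. For Thompson's groups $F\leq T$, they proved that $C^*_r(T)$ has just one maximal ideal, and that amenability of $F$ would give it infinitely many ideals \cite[Theorems 4.6 and 4.8]{BBLS}. It has since been shown that $F$ is not amenable (\cite{OAI26}, see also \cite{KL26}), so that $T$ is C*-simple by \cite[Corollary 4.2]{LBMB18}.

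The ideals in \cite[Theorem 4.8]{BBLS} are built from one-sided derivatives of piecewise linear maps. Our first result shows that the conclusion has a general cause. Let $J_k$ be the kernel in $C^*_r(G)$ of the permutation representation of $G$ on the set $(\partial_FG)^k$.

\begin{thm}[Theorem \ref{thm:chain}]\label{thm:A}
Let $G$ be a group such that $G/R(G)$ is not C*-simple. Then
\[
J_1\supsetneq J_2\supsetneq J_3\supsetneq\cdots,\qquad \bigcap_{k\geq1}J_k=\ker\big(C^*_r(G)\to C^*_r(G/R(G))\big).
\]
Each quotient $C^*_r(G)/J_k$ has a unique maximal ideal and no tracial state.
\end{thm}

\begin{cor}[Corollary \ref{cor:dichotomy}]\label{cor:B}
For a group $G$ with trivial amenable radical, the following are equivalent:
\begin{enumerate}[\upshape(1)]
\item $G$ is C*-simple;
\item $C^*_r(G)$ has finitely many ideals;
\item $C^*_r(G)$ has a minimal nonzero ideal.
\end{enumerate}
\end{cor}

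For the groups covered by Le Boudec's criterion, we show that there are in fact continuum many ideals (Proposition \ref{prop:continuum}).

Our main result describes all ideals for one group in the gap between uniqueness of the trace and simplicity. We know of no earlier description of the ideal lattice for such a group. A family of finite subtrees of a tree is \emph{hereditary} if it contains every subtree of each of its members. Subtrees are always nonempty, but families may be empty.

\begin{thm}[Theorem \ref{thm:lattice} and Corollary \ref{cor:consequences}]\label{thm:C}
There is a countable group $G$ with trivial amenable radical, acting on a tree $\cB$, for which the following holds. For every subtree $S\subseteq\cB$, the group $H_S$ of elements fixing all vertices at distance at most one from $S$ is amenable, and:
\begin{enumerate}[\upshape(1)]
\item the map $\cK\mapsto\bigcap_{S\in\cK}\ker\lambda_{G/H_S}$ is an order-reversing bijection from the $G$-invariant hereditary families of finite subtrees of $\cB$ onto the ideals of $C^*_r(G)$;
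\item the primitive ideals are exactly the ideals $\ker\lambda_{G/H_C}$, where $C$ is a finite or infinite subtree of $\cB$;
\item every ideal is generated by elements of $\Zz[G]$;
\item there are $2^{\aleph_0}$ ideals, and exactly one of them is maximal.
\end{enumerate}
\end{thm}

Thus every representation of this group which is weakly contained in the regular one is weakly equivalent to a permutation representation. By (3), the group also has the ideal separation property of Austad and Thiel \cite{AT25}.

The proof of Theorem \ref{thm:A} extends to $k$-tuples a boundary argument which, for $k=1$, goes back to \cite{BKKO17}, \cite{Ka17} and \cite{KS22}, and combines it with tensor powers. The group in Theorem \ref{thm:C} is a countable subgroup of a Burger--Mozes group \cite{BM00} of infinite valency, in the spirit of \cite{LB17} and \cite{IO17}. Its ideals are generated by products $(1-\lambda_{g_1})\cdots(1-\lambda_{g_k})$ of elements with disjoint supports. For $k=2$, such products are the tool of Haagerup and Olesen \cite{HO17}. The idea of attaching subtrees to a representation by means of fixed vectors is due to Ol'shanski\u{\i} \cite{Ol77}, in the setting of continuous representations of the full automorphism group of a tree. The key observation here is that, for our group, the projections onto these fixed vectors commute with the continuous functions on the compactified tree (Lemma \ref{lem:commute}). This allows us to apply the Effros--Hahn theorem for amenable groupoids \cite{IW09}. For recent related work on kernels of quasi-regular representations, see \cite{Hu26}.

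We do not obtain a description of the ideals for general groups. In particular, we do not know whether every primitive ideal of the reduced C*-algebra of a countable exact group is induced from an amenable subgroup. Nor do we know whether a reduced group C*-algebra with a unique tracial state can have exactly $\aleph_0$ ideals.

\section{Weak containment and fixed vectors}

Groups are discrete, representations are unitary, and ideals are closed and two-sided. We write $C^*_\pi(G)$ for the C*-algebra generated by a representation $\pi$, and $\prec$ for weak containment. Weak containment is preserved by induction and by tensor products, see \cite[Appendix F]{BHV08}.

If $H\leq G$ is amenable, then the quasi-regular representation $\lambda_{G/H}$ extends to $C^*_r(G)$, and we denote its kernel by $I_H$. In the language of \cite{BBLS}, this is the ideal induced from the augmentation ideal of $C^*(H)$.

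\begin{lemma}\label{lem:quasi}
Let $G$ be a group.
\begin{enumerate}[\upshape(1)]
\item If $H\leq L\leq G$ and $L$ is amenable, then $I_H\subseteq I_L$.
\item If $(H_i)$ is a net of amenable subgroups and $1_{H_i}\to1_H$ pointwise, then $H$ is an amenable subgroup and $\bigcap_iI_{H_i}\subseteq I_H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). The trivial representation of $L$ is weakly contained in $\lambda_{L/H}$. Now induce to $G$.

(2). The set $H$ is a subgroup, and each of its finite subsets lies in some $H_i$, so it is amenable. The GNS representation of the positive definite function $1_H$ is $\lambda_{G/H}$, and likewise for $H_i$. This gives the inclusion.
\end{proof}

The next notion lets us work with eigenvectors in place of approximate eigenvectors.

\begin{definition}
A representation $\pi$ of $G$ is \emph{saturated} if every state on $C^*_\pi(G)$ is a vector state. A \emph{joint eigenspace} of $\pi$ is a subspace of the form $\{\xi:\pi(g_j)\xi=z_j\xi\text{ for all }j\}$, for a possibly empty family of elements $g_j\in G$ and scalars $z_j$ of modulus one.
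\end{definition}

Every representation $\pi$ is weakly equivalent to a saturated one, namely the universal representation of $C^*_\pi(G)$.

\begin{lemma}\label{lem:saturated}
Let $\pi$ be a saturated representation of $G$, and let $E$ be a nonzero joint eigenspace which is invariant under a subgroup $L$. Then the representation of $L$ on $E$ is saturated.
\end{lemma}

\begin{proof}
A state $\psi$ on the C*-algebra generated by $\pi(L)|_E$ is a weak* limit of convex combinations of vector states given by unit vectors in $E$. Regard these combinations as states on $C^*_\pi(G)$ and take a cluster point. It is the vector state of some unit vector $\xi$, and it agrees with $\psi$ on $L$. It takes the value $z_j$ at $\pi(g_j)$, which forces $\xi\in E$.
\end{proof}

In particular, if $g_1,\dots,g_k$ commute and $\pi$ is saturated, then every point in the joint spectrum of $\pi(g_1),\dots,\pi(g_k)$ is a joint eigenvalue.

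\subsection*{Groups with few ideals}
We say that a group $L$ has \emph{property} (U) if each of its nonzero representations weakly contains the trivial one. Equivalently, $C^*(L)$ has a unique maximal ideal.

\begin{lemma}\label{lem:U}
\leavevmode
\begin{enumerate}[\upshape(1)]
\item In the setting of Lemma \ref{lem:saturated}, if $L$ has property \textup{(U)}, then $E$ contains a nonzero $L$-fixed vector.
\item Property \textup{(U)} is preserved by extensions and directed unions.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). By Lemma \ref{lem:saturated}, the trivial character of $L$ is a vector state of $E$.

(2). Suppose that $N\unlhd L$ and $L/N$ have property (U), and let $\pi$ be a nonzero saturated representation of $L$. By (1), the space of $N$-fixed vectors is nonzero. The representation of $L/N$ on it weakly contains the trivial one, as required. If $L=\bigcup_iL_i$ is a directed union, choose states on $C^*_\pi(L)$ which are equal to $1$ on $\pi(L_i)$. They converge to the trivial character.
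\end{proof}

We shall need an infinite amenable group $\Lambda$ with the following stronger property:
\begin{equation}\label{eq:star}
\lambda_\Lambda\prec\sigma\quad\text{for every representation $\sigma$ of $\Lambda$ with $\sigma(\Lambda)\neq\{1\}$.}
\end{equation}
Such a group has property (U), and the augmentation ideal is the only nonzero proper ideal of $C^*(\Lambda)$. The following example is known, compare \cite{BHPS76}. We include the short argument.

\begin{example}\label{ex:hall}
Let $\Lambda$ be Hall's universal group \cite{Ha59}. It is countably infinite, locally finite and simple. It contains every finite group, and every isomorphism between two of its finite subgroups is induced by an inner automorphism. We claim that it satisfies \eqref{eq:star}.

Let $\sigma(\Lambda)\neq\{1\}$, so that $\sigma$ is injective on $\Lambda$, and let $K\leq\Lambda$ be finite. The inclusion of $K$ extends to an embedding of $A\rtimes K$, where $A=(\Zz/2\Zz)^K$. Some nontrivial character of $A$ occurs in $\sigma$. Since $\Aut(A)$ permutes the nontrivial characters transitively, all of them occur. One of them has a free $K$-orbit, and a unit eigenvector $\xi$ for it satisfies $\langle\sigma(k)\xi,\xi\rangle=0$ for all $k\in K\setminus\{e\}$. As $K$ was arbitrary, $\lambda_\Lambda\prec\sigma$.
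\end{example}

\begin{lemma}\label{lem:product}
Let $\Lambda$ be an infinite amenable group satisfying \eqref{eq:star}. Let $Q$ be a group with a normal subgroup $\Delta=\Lambda_1\times\cdots\times\Lambda_k$, where $\Lambda_i\cong\Lambda$. Suppose that $Q$ permutes the factors $\Lambda_i$ by conjugation, and that every element of $Q\setminus\Delta$ moves at least one of them. If $\sigma$ is a representation of $Q$ with $\prod_i(1-\sigma(s_i))\neq0$ for some $s_i\in\Lambda_i$, then $\lambda_Q\prec\sigma$.
\end{lemma}

\begin{proof}
The augmentation ideal $J$ of $C^*(\Lambda)$ is simple and essential. Hence $J^{\otimes k}$ is a simple essential ideal of $C^*(\Delta)=C^*(\Lambda)^{\otimes k}$, where tensor products are minimal. Since $\sigma$ does not vanish on $J^{\otimes k}$, it is faithful on $C^*(\Delta)$.

The canonical trace of $C^*(\Delta)$ therefore extends to a state $\varphi$ on $C^*_\sigma(Q)$. As $\Delta$ is amenable, we may take $\varphi$ invariant under conjugation by $\Delta$. Regard $\varphi$ as a function on $Q$, and let $q\in Q\setminus\Delta$. The $\Delta$-translates of the GNS vector are orthonormal, so Bessel's inequality gives $\sum_{d\in\Delta}|\varphi(qd)|^2\leq1$. If $q$ moves $\Lambda_i$, then the elements $sqs^{-1}=q(q^{-1}sq)s^{-1}$, $s\in\Lambda_i$, are pairwise distinct and lie in $q\Delta$. The function $\varphi$ is constant on them, so $\varphi(q)=0$. Thus $\varphi=1_{\{e\}}$.
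\end{proof}

\section{Powers of the Furstenberg boundary}

Let $G$ be a group and put $X\coloneqq\partial_FG$. The action on $X$ is minimal and strongly proximal: the orbit closure of any probability measure on $X$ contains every point mass. We use the following facts from \cite[Sections 2 and 3]{BKKO17}, see also \cite[Section 3]{BBLS}. The space $X$ is totally disconnected, and the fixed point set of every $g\in G$ is clopen. The stabilizers $G_x$ are amenable and their intersection is $R(G)$. Finally, $G/R(G)$ is C*-simple if and only if $G_x=R(G)$ for all $x\in X$.

For $k\geq1$, let $\pi_k$ be the permutation representation of $G$ on $\ell^2(X^k)$. Then $\pi_k=\pi_1^{\otimes k}$. Since $\pi_k$ is a direct sum of quasi-regular representations associated with amenable subgroups, it extends to $C^*_r(G)$, with kernel
\begin{equation}\label{eq:Jk}
J_k=\bigcap_{x_1,\dots,x_k\in X}I_{G_{x_1}\cap\dots\cap G_{x_k}}.
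\end{equation}

\begin{lemma}\label{lem:limit}
Let $\varphi$ be a state on $C^*_{\pi_k}(G)$, regarded as a function on $G$, and let $x\in X$. Then there is a net $(g_j)$ in $G$ such that $\varphi(g_j^{-1}\,\cdot\,g_j)\to1_{G_x}$ pointwise.
\end{lemma}

\begin{proof}
Extend $\varphi$ to a state on $B(\ell^2(X^k))$. For $f\in C(X)$, let $M_i(f)$ be multiplication by the function $(x_1,\dots,x_k)\mapsto f(x_i)$. Consider the probability measure $\nu\coloneqq\frac1k\sum_i\varphi\circ M_i$ on $X$, and choose a net with $g_j\nu\to\delta_x$. Passing to a subnet, we may assume that the states $a\mapsto\varphi(\pi_k(g_j)^*a\pi_k(g_j))$ converge to a state $\psi$. Since $\delta_x$ is an extreme point, $\psi\circ M_i=\delta_x$ for every $i$.

Let $U$ be a clopen neighbourhood of $x$. The projection $P=\prod_iM_i(1_U)$ onto $\ell^2(U^k)$ satisfies $\psi(P)=1$, so $\psi(a)=\psi(PaP)$ for all $a$. If $g\in G_x$, take for $U$ the fixed point set of $g$. Then $P\pi_k(g)P=P$. If $g\notin G_x$, take $U$ disjoint from $gU$. Then $P\pi_k(g)P=0$. Hence $\psi(\pi_k(g))=1_{G_x}(g)$.
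\end{proof}

\begin{theorem}\label{thm:chain}
Let $G$ be a group.
\begin{enumerate}[\upshape(1)]
\item The sequence $(J_k)$ is decreasing, and its intersection is $I_{R(G)}$, the kernel of $C^*_r(G)\to C^*_r(G/R(G))$.
\item For every $k$, the ideal $J_1$ is the unique maximal ideal containing $J_k$.
\item If $G/R(G)$ is not C*-simple, then for every $k$ the quotient $C^*_r(G)/J_k$ has no tracial state, and $J_{k+1}\neq J_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1). The sequence is decreasing by \eqref{eq:Jk}. The finite intersections of stabilizers form a decreasing net of amenable subgroups with intersection $R(G)$. Both inclusions between $\bigcap_kJ_k$ and $I_{R(G)}$ thus follow from Lemma \ref{lem:quasi}.

(2). Let $I$ be a proper ideal containing $J_k$. Applying Lemma \ref{lem:limit} to a state which vanishes on $I$, we obtain $I\subseteq I_{G_x}$ for every $x$. Hence $I$ is contained in the proper ideal $J_1$.

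(3). By Lemma \ref{lem:limit}, a tracial state on $C^*_r(G)/J_k$ would equal $1_{G_x}$ for every $x\in X$. All stabilizers would then coincide with $R(G)$, contrary to the assumption.

Suppose that $J_{k+1}=J_k$, so that $\pi_{k+1}\prec\pi_k$. Tensoring repeatedly with $\pi_1$ gives $\pi_{n+1}\prec\pi_n$ for all $n\geq k$. By (1), it follows that $J_k=I_{R(G)}$. But then $C^*_r(G)/J_k=C^*_r(G/R(G))$ has a tracial state, which we have just excluded.
\end{proof}

\begin{corollary}\label{cor:dichotomy}
Let $G$ be a group with trivial amenable radical which is not C*-simple. Then $C^*_r(G)$ has infinitely many ideals and no minimal nonzero ideal.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:chain}, the ideals $J_k$ are distinct and nonzero, with zero intersection. The elements with finite conjugacy class form an amenable normal subgroup, which is therefore trivial. Hence the von Neumann algebra of $G$ is a factor, and any two nonzero ideals of $C^*_r(G)$ have nonzero intersection. A minimal nonzero ideal would thus be contained in every $J_k$, which is impossible.
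\end{proof}

The assumption on the radical cannot be dropped, since the C*-algebra of the group in Example \ref{ex:hall} has exactly three ideals.

\section{Application: groups acting on trees}

A \emph{half-tree} is one of the two components obtained by removing an edge from a tree. We begin with a lower bound for the number of ideals. It applies to the groups in \cite[Theorem A]{LB17}: there, some end has an amenable stabilizer, and every half-tree contains a translate of that end.

\begin{proposition}\label{prop:continuum}
Let $G$ be a group of automorphisms of an infinite tree without leaves. Suppose that the pointwise stabilizer of every half-tree is amenable and nontrivial. Then $C^*_r(G)$ has at least $2^{\aleph_0}$ ideals.
\end{proposition}

\begin{proof}
Every half-tree supports a nontrivial element of $G$, and this element moves an end. So every half-tree contains two disjoint half-trees. For a set $E$ of four ends, let $d(E)$ be the largest distance between the line joining two of them and the line joining the other two.

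Take two disjoint half-trees which are far apart. Choose disjoint half-trees $B_1,B_2$ in the first and $B_3,B_4$ in the second. The number $d(E)$ is the same for all sets $E$ with one end in each $B_i$, and it can be made arbitrarily large. We thus obtain quadruples $(B_{n,1},\dots,B_{n,4})$, $n\in\Nz$, for which these numbers are pairwise distinct.

Choose $g_{n,i}\in G$ supported in $B_{n,i}$ and an end $\xi_{n,i}$ which it moves. Put $E_n\coloneqq\{\xi_{n,1},\dots,\xi_{n,4}\}$ and $a_n\coloneqq\prod_{i=1}^4(1-\lambda_{g_{n,i}})$. The four factors commute. Let $H_n$ be the group of elements which fix pointwise some half-tree around each end in $E_n$. It is contained in an increasing union of pointwise stabilizers of half-trees, so it is amenable.

No nonempty product of distinct $g_{n,i}$ lies in $H_n$. Hence the state $1_{H_n}$ takes the value $1$ at $a_n$, and $a_n\notin I_{H_n}$. If $m\neq n$ and $g\in G$, then $d(gE_m)\neq d(E_n)$, so $gE_m$ misses some $B_{n,i}$. Then $g_{n,i}$ fixes the coset $gH_m$, and $a_n$ annihilates $\delta_{gH_m}$. Thus $a_n\in I_{H_m}$. It follows that the ideals $\bigcap_{m\in A}I_{H_m}$, $A\subseteq\Nz$, are pairwise distinct.
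\end{proof}

\subsection*{The group}
For the rest of the paper, fix a countably infinite amenable group $\Lambda$ satisfying \eqref{eq:star}, for instance the one in Example \ref{ex:hall}. Let $\Lambda$ act on $\Omega\coloneqq\Lambda\sqcup\{\infty\}$ by left translation on $\Lambda$, fixing $\infty$.

Let $\cT$ be the tree whose edges are coloured by $\Omega$ in such a way that each colour occurs exactly once at each vertex, and let $V$ be its vertex set. An automorphism $g$ of $\cT$ maps the edges at $v$ to the edges at $gv$, and so defines a permutation $\alpha(g,v)$ of $\Omega$. We have $\alpha(gh,v)=\alpha(g,hv)\alpha(h,v)$. Call an edge $\{v,w\}$ \emph{singular} for $g$ if $\alpha(g,v)\neq\alpha(g,w)$.

\begin{definition}
Let $G$ be the group of all $g\in\Aut(\cT)$ which have finitely many singular edges and satisfy $\alpha(g,v)\in\Lambda$ for all $v\in V$.
\end{definition}

The group $G$ is countable. It contains the colour-preserving automorphisms, so it is transitive on $V$.

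A \emph{block} is a component of the forest obtained from $\cT$ by deleting the edges of colour $\infty$. We write $[v]$ for the block containing $v$, and $\bar v$ for the other endpoint of the edge of colour $\infty$ at $v$. Contracting each block to a point yields a tree $\cB$, whose edges are the pairs $\{v,\bar v\}$. The group $G$ acts on $\cB$, transitively on the vertices.

If an edge $\{v,w\}$ has colour $c$, then $\alpha(g,v)c=\alpha(g,w)c$. Since $\Lambda$ acts freely on itself, the function $\alpha(g,\cdot)$ is constant on blocks for every $g\in G$. Conversely, given $v,v'\in V$ and a function $V\to\Lambda$ which is constant on blocks, there is a unique automorphism $g$ with $gv=v'$ for which $\alpha(g,\cdot)$ is this function. An element of $G$ which fixes two vertices of a block fixes both endpoints of an edge in it, so its permutation on that block is trivial. Therefore:
\begin{equation}\label{eq:rigid}
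\text{if $g\in G$ fixes two vertices of a block, it fixes the block pointwise.}
\end{equation}

Let $B_v$ be the half-tree which contains $v$ but not $\bar v$, and let $R_v\leq G$ be the group of elements fixing every vertex outside $B_v$. The elements of $R_v$ also fix $v$, and $gR_vg^{-1}=R_{gv}$ for $g\in G$. The homomorphism $\alpha(\cdot,v)\colon R_v\to\Lambda$ is split by the subgroup $\Lambda_v\cong\Lambda$ of those $g\in R_v$ for which $\alpha(g,\cdot)$ is constant on $B_v$. Writing $K_v$ for its kernel, we have $R_v=K_v\rtimes\Lambda_v$.

Given a subtree $S\subseteq\cB$, let $H_S\leq G$ be the group of elements which fix every block of $S$ pointwise. This is the group appearing in Theorem \ref{thm:C}. Put
\[
\partial S\coloneqq\{u\in V:[u]\notin S,\ [\bar u]\in S\}.
\]

\begin{lemma}\label{lem:structure}
For every subtree $S\subseteq\cB$ and every $v\in V$, we have
\[
H_S=\bigoplus_{u\in\partial S}R_u,\qquad K_v=\bigoplus_{w\in[v]\setminus\{v\}}R_{\bar w},\qquad G_v=R_v\times R_{\bar v}.
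\]
These groups, as well as $R_v$, are amenable and have property \textup{(U)}.
\end{lemma}

\begin{proof}
The half-trees $B_u$, $u\in\partial S$, partition the set of vertices outside the blocks of $S$. An element $g\in H_S$ preserves each of them, and its restriction to $B_u$, extended by the identity, belongs to $R_u$. This restriction is trivial unless some singular edge of $g$ has an endpoint in $B_u$, and this happens for only finitely many $u$. This proves the first formula. The second follows because $K_v=R_v\cap H_{[v]}$. The third is proved by the same restriction argument.

Let $R_v^{(n)}$ be the subgroup of those $g\in R_v$ whose singular edges lie in the ball of radius $n$ around $[\bar v]$ in $\cB$. Then $R_v^{(0)}$ is trivial, $R_v=\bigcup_nR_v^{(n)}$, and
\[
R_v^{(n+1)}=\Big(\bigoplus_{w\in[v]\setminus\{v\}}R_{\bar w}^{(n)}\Big)\rtimes\Lambda_v.
\]
All the groups in question are thus obtained from $\Lambda$ by extensions and directed unions. These operations preserve amenability and, by Lemma \ref{lem:U}, property (U).
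\end{proof}

Let $\oT$ be the union of $V$ and the set of ends of $\cT$, with the topology generated by the half-trees, each taken together with its ends. This is a compact metrizable space in which half-trees are clopen and $V$ is dense. The \emph{branches} at $v$ are the half-trees obtained by removing $v$. The complements of finite unions of branches at $v$ form a neighbourhood basis of $v$. Since the vertex stabilizers are amenable, the action of $G$ on $\oT$ is topologically amenable \cite[Proposition 5.2.1 and Lemma 5.2.6]{BO08}.

\begin{lemma}\label{lem:boundary}
For every $v\in V$, there is a sequence $(t_n)$ in $G$ such that $t_n\nu\to\delta_v$ for every probability measure $\nu$ on $\oT$. Moreover, $R(G)=\{e\}$.
\end{lemma}

\begin{proof}
Let $D_1,D_2,\dots$ be distinct branches at $v$, and let $t_n$ be the colour-preserving automorphism which reverses the edge joining $v$ to $D_n$. It exchanges $D_n$ with its complement. As $\nu(D_n)\to0$, we get $(t_n\nu)(D_n)\to1$, and hence $t_n\nu\to\delta_v$.

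The set of $R(G)$-invariant probability measures on $\oT$ is nonempty, closed and $G$-invariant. So it contains $\delta_v$ for every $v\in V$, which means that $R(G)$ acts trivially on $\cT$.
\end{proof}

\subsection*{From ideals to subtrees}
We abbreviate $I_{H_S}$ to $I_S$. For an ideal $I$ of $C^*_r(G)$, define
\[
\cK(I)\coloneqq\{S\subseteq\cB\text{ a finite subtree}:I\subseteq I_S\}.
\]
This family is $G$-invariant, and it is hereditary by Lemma \ref{lem:quasi}(1).

\begin{lemma}\label{lem:vertices}
If $I$ is a proper ideal, then $\cK(I)$ contains every subtree with a single vertex.
\end{lemma}

\begin{proof}
Let $v\in V$. Take a state on $C^*_r(G)$ vanishing on $I$, and extend it to $C(\oT)\rtimes_rG$. Conjugating by the elements $t_n$ of Lemma \ref{lem:boundary} and passing to a cluster point, we obtain a state $\psi$ which vanishes on $I$ and restricts to $\delta_v$ on $C(\oT)$. If $gv\neq v$, choose a clopen neighbourhood $U$ of $v$ disjoint from $gU$. Then $\psi(\lambda_g)=\psi(1_U\lambda_g1_U)=0$.

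The positive definite function $\psi|_G$ is thus supported on $G_v$, so its GNS representation is induced from a nonzero representation of $G_v$. Since $G_v$ has property (U), we conclude that $I\subseteq I_{G_v}$. This holds for every $v\in V$.

Now let $w_1,w_2,\dots$ be distinct vertices of a block $b$. By \eqref{eq:rigid}, we have $1_{G_{w_n}}\to1_{H_b}$ pointwise. Lemma \ref{lem:quasi}(2) gives $I\subseteq I_b$.
\end{proof}

Let $S\subseteq\cB$ be a finite subtree with at least one edge. Let $\lf(S)$ be the set of $v\in V$ such that $[v]$ is a leaf of $S$ and $\{v,\bar v\}$ is an edge of $S$. This set has at least two elements, one for each leaf. The half-trees $B_v$, $v\in\lf(S)$, are pairwise disjoint, so the corresponding groups $R_v$ commute. A subtree which has a block in each of these half-trees contains every leaf of $S$, and hence contains $S$. Consequently, for every subtree $S'\subseteq\cB$,
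\begin{equation}\label{eq:miss}
S\not\subseteq S'\quad\Longrightarrow\quad R_v\leq H_{S'}\text{ for some }v\in\lf(S).
\end{equation}

In a given representation of $G$, we write $p_v$ for the projection onto the $R_v$-fixed vectors, and we put
\[
q_S\coloneqq\prod_{v\in\lf(S)}(1-p_v).
\]
Our next goal is to show that these projections determine members of $\cK(I)$. We first treat one leaf.

\begin{lemma}\label{lem:leaf}
If $\sigma$ is a representation of $R_v$ with $\sigma(R_v)\neq\{1\}$, then $\lambda_{R_v/K_v}\prec\sigma$.
\end{lemma}

\begin{proof}
We may assume that $\sigma$ is saturated. If $\sigma$ is trivial on $K_v$, the claim follows from \eqref{eq:star}. Otherwise, there are $w\in[v]\setminus\{v\}$ and $k\in R_{\bar w}$ such that $\sigma(k)$ has an eigenvalue $z\neq1$. Let $L$ be the sum of the other summands of $K_v$ in Lemma \ref{lem:structure}. It commutes with $k$ and has property (U). By Lemma \ref{lem:U}(1), there is an $L$-fixed unit vector $\eta$ with $\sigma(k)\eta=z\eta$.

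Let $g\in R_v\setminus K_v$. By \eqref{eq:rigid} we have $g^{-1}w\neq w$, so $g^{-1}kg\in L$. Hence $\sigma(g)\eta$ is fixed by $k$ and is orthogonal to $\eta$. The function $\varphi=\langle\sigma(\cdot)\eta,\eta\rangle$ therefore equals $1$ on $L$ and vanishes outside $K_v$.

Let $s_1,s_2,\dots$ be distinct elements of $\Lambda_v$. The vertices $s_nw$ are distinct, so each element of $K_v$ lies in $s_nLs_n^{-1}$ for all large $n$. Thus $\varphi(s_n^{-1}\,\cdot\,s_n)\to1_{K_v}$ pointwise.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $I$ be an ideal of $C^*_r(G)$, and let $S\subseteq\cB$ be a finite subtree with at least one edge. If $q_S\neq0$ in some representation of $C^*_r(G)/I$, then $S\in\cK(I)$.
\end{proposition}

\begin{proof}
If $\xi$ is a nonzero vector in the range of $q_S$ and $v\in\lf(S)$, then $\xi-g\xi\neq0$ for some $g\in R_v$, and this vector is again in the range of $q_S$. Repeating this for all leaves gives $g_v\in R_v$ with $\prod_v(1-\lambda_{g_v})\notin I$.

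Let $\pi$ be the universal representation of $C^*_r(G)/I$, which is saturated. The joint spectrum of the commuting unitaries $\pi(g_v)$ contains a point none of whose coordinates is $1$. So there is a nonzero vector $\xi$ satisfying, for every $v\in\lf(S)$, a condition of the form
\begin{equation}\label{eq:first}
\pi(g_v)\xi=z_v\xi,\qquad g_v\in R_v,\ z_v\neq1.
\end{equation}
We claim that, one leaf at a time, \eqref{eq:first} can be replaced by a condition of the form
\begin{equation}\label{eq:second}
\xi\text{ is fixed by }K_v\text{ and }\pi(s_v)\xi=z'_v\xi,\qquad s_v\in\Lambda_v,\ z_v'\neq1,
\end{equation}
so that the system still has a nonzero solution. Indeed, fix $v$ and let $E$ be the joint eigenspace defined by the current conditions at the other leaves. It is invariant under $R_v$, which acts nontrivially on it. By Lemmas \ref{lem:saturated} and \ref{lem:leaf}, every state on $C^*(R_v/K_v)$ is given by a unit vector in $E$. For $s_v\in\Lambda_v\setminus\{e\}$, there is such a state whose value at $s_v$ has modulus one and is different from $1$. This proves the claim.

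By Lemma \ref{lem:structure}, we have $H_S=L\times\prod_{v\in\lf(S)}K_v$, where $L$ is the sum of those $R_u$, $u\in\partial S$, for which $[\bar u]$ is not a leaf of $S$. The group $L$ has property (U) and commutes with $R_v$ for all $v\in\lf(S)$. By Lemma \ref{lem:U}(1), there is a nonzero $H_S$-fixed vector $\xi$ satisfying \eqref{eq:second} at every leaf. It is orthogonal to the range of each $p_v$, $v\in\lf(S)$, so it belongs to
\[
E_S\coloneqq\{\eta:\eta\text{ is fixed by }H_S\text{ and }q_S\eta=\eta\}.
\]

The setwise stabilizer $N$ of $S$ preserves $E_S$. Denote the resulting representation of $N$ by $\sigma$. If $g\notin N$, then $S\not\subseteq gS$ because $S$ is finite. By \eqref{eq:miss}, there is $v\in\lf(S)$ with $R_v\leq gH_Sg^{-1}$. Hence $\pi(g)E_S$ lies in the range of $p_v$ and is orthogonal to $E_S$. It follows that $\pi$ contains $\Ind_N^G\sigma$.

Put $Q\coloneqq N/H_S$. The group $\Delta\coloneqq\prod_{v\in\lf(S)}\Lambda_v$ embeds in $Q$, and the image of $\Lambda_v$ coincides with that of $R_v$. So $Q$ permutes the factors of $\Delta$ in the way it permutes the leaves of $S$. An element of $N$ which fixes all leaves of $S$ fixes $S$ pointwise. It therefore fixes at least two vertices in each block of $S$ which is not a leaf, and by \eqref{eq:rigid} it lies in $\Delta H_S$. Finally, $\prod_v(1-\sigma(s_v))\xi\neq0$. Lemma \ref{lem:product} now gives $\lambda_{N/H_S}\prec\sigma$. Inducing to $G$, we obtain $\lambda_{G/H_S}\prec\pi$.
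\end{proof}

\subsection*{From subtrees to ideals}
We now show that $\cK(I)$ determines $I$. Here it is essential that $\Lambda$ is infinite.

\begin{lemma}\label{lem:commute}
In any unital representation of $C(\oT)\rtimes_rG$, the projections $p_v$, $v\in V$, commute with each other and with $C(\oT)$.
\end{lemma}

\begin{proof}
Regard $B_v$ as a clopen subset of $\oT$, and put $U_v\coloneqq B_v\setminus\{v\}$. This open set is the disjoint union of infinitely many branches at $v$, which are permuted transitively by $\Lambda_v$. The spectral measure of an $R_v$-fixed vector gives all of them the same mass, and this mass must be zero. Thus
\begin{equation}\label{eq:kill}
fp_v=p_vf=0\qquad\text{for all }f\in C_0(U_v).
\end{equation}
Any $f\in C(\oT)$ is the sum of $(f-f(v))1_{B_v}\in C_0(U_v)$ and a function which is constant on $B_v$. The latter is $R_v$-invariant and so commutes with $p_v$. Hence $f$ commutes with $p_v$.

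Let $u\neq v$. If $B_u\subseteq B_v$, then $p_v\leq p_u$, and symmetrically. If $B_u$ and $B_v$ are disjoint, then $R_u$ and $R_v$ commute, and so do $p_u$ and $p_v$. In the remaining case, we have $B_u\cup B_v=\oT$, $u\in B_v$ and $v\in B_u$. Then $U_u$ and $U_v$ cover $\oT$, and we can write $1=f+f'$ with $f\in C_0(U_u)$ and $f'\in C_0(U_v)$. By \eqref{eq:kill}, $p_up_v=p_ufp_v+p_uf'p_v=0$.
\end{proof}

We shall use the following case of the theorem of Ionescu and Williams \cite{IW09}: \emph{if a countable group $G$ acts amenably on a compact metrizable space $Y$, then every primitive ideal of $C(Y)\rtimes G$ is the kernel of the representation induced from a point $y\in Y$ and an irreducible representation $\sigma$ of $G_y$.} In that representation, $G$ acts by $\Ind_{G_y}^G\sigma$, and $f\in C(Y)$ acts on the fibre over $gG_y$ as the scalar $f(gy)$. Recall also that the stabilizers of an amenable action are amenable.

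\begin{proposition}\label{prop:upper}
For every ideal $I$ of $C^*_r(G)$, we have $I=\bigcap_{S\in\cK(I)}I_S$.
\end{proposition}

\begin{proof}
Denote the intersection by $I'$. Clearly $I\subseteq I'$. Let $\varphi$ be a state on $C^*_r(G)$ which vanishes on $I$. We must show that it vanishes on $I'$.

Extend $\varphi$ to a state on $C(\oT)\rtimes_rG$, with GNS space $\cH$ and cyclic vector $\xi$. By Lemma \ref{lem:commute}, the image of $C(\oT)$ and the projections $p_v$ generate a separable commutative C*-algebra $C(Y)\subseteq B(\cH)$. It is normalized by $G$. The space $Y$ admits a continuous equivariant map to $\oT$, so $G$ acts amenably on it.

Let $S$ be a finite subtree with at least one edge. We claim that
\begin{equation}\label{eq:support}
S\notin\cK(I)\quad\Longrightarrow\quad q_S=0\text{ on }\cH.
\end{equation}
The closed span of $G\xi$ is a representation of $C^*_r(G)/I$. If $S\notin\cK(I)$, then $q_S$ vanishes on this subspace, by Proposition \ref{prop:lower}. Since $q_S$ commutes with $C(\oT)$, it annihilates all vectors $fg\xi$ with $f\in C(\oT)$ and $g\in G$. This proves \eqref{eq:support}.

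The kernel of the representation of $C(Y)\rtimes G$ on $\cH$ is the intersection of the primitive ideals containing it. Take one of these, induced from a pair $(y,\sigma)$. It is enough to prove that $\Ind_{G_y}^G\sigma$ vanishes on $I'$.

Put $Z\coloneqq\{v\in V:p_v(y)=1\}$, and let $L$ be the group generated by the $R_v$ with $v\in Z$. Note that
\begin{equation}\label{eq:down}
B_u\subseteq B_v\text{ and }v\in Z\quad\Longrightarrow\quad u\in Z.
\end{equation}
For $h\in R_v$, the element $(1-\lambda_h)p_v$ acts as zero on $\cH$, and hence also in the induced representation. Applying it to the fibre over $G_y$, we see that $L\leq G_y$ and that $\sigma$ is trivial on $L$. As $G_y$ preserves $Z$, it normalizes $L$. By amenability, $\sigma\prec\lambda_{G_y/L}$, and so $\Ind_{G_y}^G\sigma\prec\lambda_{G/L}$. It remains to prove that $I'\subseteq I_L$.

Call an edge $\{v,\bar v\}$ of $\cB$ \emph{active} if neither $v$ nor $\bar v$ lies in $Z$. We distinguish three cases.

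\emph{Case 1: there is an active edge.} By \eqref{eq:down}, an edge lying between two active edges is active. So the active edges form a subtree $C\subseteq\cB$. If $S\subseteq C$ is a finite subtree with at least one edge, then $q_S(y)=1$, and $S\in\cK(I)$ by \eqref{eq:support}. The groups $H_S$ decrease to $H_C$, so Lemma \ref{lem:quasi}(2) gives $I'\subseteq I_C$.

Let $u\in\partial C$. The half-tree $B_{\bar u}$ contains one of the two half-trees of an active edge, so $\bar u\notin Z$ by \eqref{eq:down}. Since $\{u,\bar u\}$ is not active, $u\in Z$. By Lemma \ref{lem:structure}, we get $H_C\leq L$, and hence $I'\subseteq I_C\subseteq I_L$.

\emph{Case 2: some block $b$ satisfies $\partial b\subseteq Z$.} Then $H_b\leq L$. Since $I$ is proper, Lemma \ref{lem:vertices} gives $I'\subseteq I_b\subseteq I_L$.

\emph{Case 3: neither of the above holds.} Starting from any block $b_0$, choose inductively $u_n\in\partial b_{n-1}\setminus Z$ and put $b_n\coloneqq[u_n]$. There are no active edges, so $\bar u_n\in Z$. In particular $u_{n+1}\neq\bar u_n$, and $(b_n)$ is a ray in $\cB$. The half-trees $B_{u_n}$ therefore decrease and have no vertex in common.

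Along a subsequence, the functions $1_{H_{b_n}}$ converge pointwise to some $1_H$. By Lemmas \ref{lem:vertices} and \ref{lem:quasi}(2), we have $I'\subseteq I_H$. Let $g\in H$. Choose $n$ such that $g\in H_{b_n}$ and $B_{u_n}$ contains no singular edge of $g$. Then $g$ fixes $B_{u_n}$ pointwise, so $g\in R_{\bar u_n}\leq L$. Thus $H\leq L$ and $I'\subseteq I_H\subseteq I_L$.
\end{proof}

For every finite subtree $S\subseteq\cB$ with at least one edge, choose elements $s_v\in\Lambda_v\setminus\{e\}$, $v\in\lf(S)$, and put
\[
a_S\coloneqq\prod_{v\in\lf(S)}(1-\lambda_{s_v})\in\Zz[G].
\]

\begin{theorem}\label{thm:lattice}
The maps $I\mapsto\cK(I)$ and $\cK\mapsto\bigcap_{S\in\cK}I_S$ are mutually inverse order-reversing bijections between the ideals of $C^*_r(G)$ and the $G$-invariant hereditary families of finite subtrees of $\cB$. Every proper ideal $I$ is generated by the elements $a_S$ with $S\notin\cK(I)$.
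\end{theorem}

\begin{proof}
Let $S$ be a finite subtree with at least one edge. No nonempty product of distinct $s_v$ lies in $H_S$, so the state $1_{H_S}$ takes the value $1$ at $a_S$. Hence $a_S\notin I_S$. Suppose next that $S'$ is a subtree none of whose translates contains $S$. By \eqref{eq:miss}, every coset $gH_{S'}$ is fixed by some $s_v$. Since the factors of $a_S$ commute, $a_S\in I_{S'}$.

Let $\cK$ be an invariant hereditary family and put $I\coloneqq\bigcap_{S'\in\cK}I_{S'}$. Clearly $\cK\subseteq\cK(I)$. If $\cK$ is empty, then $I=C^*_r(G)$ and $\cK(I)$ is empty too. Otherwise, $\cK$ contains all subtrees with one vertex, by transitivity. Any finite subtree $S\notin\cK$ then has an edge, and $a_S\in I\setminus I_S$ by the first paragraph. Hence $\cK(I)=\cK$. Together with Proposition \ref{prop:upper}, this proves the first assertion.

Let $I$ be a proper ideal, and let $I_0$ be the ideal generated by the $a_S$ with $S\notin\cK(I)$. We have just seen that $I_0\subseteq I$. Since $a_S\notin I_S$, we also have $\cK(I_0)\subseteq\cK(I)$. Therefore $I_0=I$.
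\end{proof}

\begin{corollary}\label{cor:consequences}
The group $G$ has trivial amenable radical, and:
\begin{enumerate}[\upshape(1)]
\item $C^*_r(G)$ has exactly $2^{\aleph_0}$ ideals;
\item it has a unique maximal ideal, which equals $I_b$ for every block $b$;
\item its primitive ideals are exactly the ideals $I_C$, where $C\subseteq\cB$ is a subtree;
\item the ideal $J_k$ of Theorem \ref{thm:chain} corresponds to the family of subtrees spanned by at most $k$ vertices of $\cB$.
\end{enumerate}
\end{corollary}

\begin{proof}
The radical is trivial by Lemma \ref{lem:boundary}.

(1). Proposition \ref{prop:continuum} applies to the action on $\cB$, and $C^*_r(G)$ is separable.

(2). The subtrees with one vertex form the smallest nonempty invariant hereditary family.

(3). In a separable C*-algebra, the primitive ideals are the prime ones. They correspond to the nonempty families $\cK$ which are not the union of two strictly smaller invariant hereditary families. These are the nonempty families which are \emph{directed}, in the sense that any two members have translates inside a common member. Indeed, a directed family clearly has no such decomposition. If $S,S'\in\cK$ have no translates inside a common member, then $\cK$ is the union of the family of members containing no translate of $S$ and the family of members containing no translate of $S'$.

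For a subtree $C$, Lemma \ref{lem:quasi} shows that $I_C$ is the intersection of the $I_S$ over the finite subtrees $S\subseteq C$. So $\cK(I_C)$ consists of the translates of these subtrees, and it is directed. Conversely, a nonempty directed family $\cK$ is countable, and so it contains a sequence $S_1\subseteq S_2\subseteq\cdots$ such that every member has a translate inside some $S_n$. Then $\cK=\cK(I_C)$ for $C=\bigcup_nS_n$.

(4). By (2) and Theorem \ref{thm:chain}(2), the representation $\pi_1$ is weakly equivalent to $\lambda_{G/H_b}$. Hence $\pi_k$ is weakly equivalent to the permutation representation on $(G/H_b)^k$. The stabilizers for that action are the groups $H_{b_1}\cap\dots\cap H_{b_k}$, with $b_1,\dots,b_k$ arbitrary blocks. By \eqref{eq:rigid}, such an intersection equals $H_S$, where $S$ is the subtree spanned by $b_1,\dots,b_k$. Subtrees of this form make up an invariant hereditary family, so the claim follows from Theorem \ref{thm:lattice}.
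\end{proof}

\end{document}
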